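\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\vN}{\mathrm{L}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title{Strictly compressed subgroups and free complements in free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the free complementation problem for non-cyclic subgroups of a
free group $F$. If a finitely generated subgroup $H$ has smaller rank than
each of its proper overgroups, we show that the von Neumann algebra
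$\vN(H)$ is freely complemented in $\vN(F)$. This rank condition is
decidable, and it holds exactly when $\vN(H)$ is freely complemented in
$\vN(K)$ for every finitely generated $K$ between $H$ and $F$. We deduce
that every non-elementary, locally quasiconvex, virtually free-by-cyclic
hyperbolic group has a finite index subgroup whose von Neumann algebra is
a free group factor. This applies to non-elementary one-relator groups
with torsion or with negative immersions, and to non-elementary convex
cocompact Kleinian groups of infinite covolume.
\end{abstract}

\section{Introduction}

A decomposition $F=H*H'$ of a free group gives a decomposition
$\vN(F)=\vN(H)*\vN(H')$ of its von Neumann algebra. In general, a von
Neumann subalgebra $Q$ of a tracial von Neumann algebra $M$ is called
\emph{freely complemented} if $M=Q*N$ for some subalgebra $N$. The problem
of recognizing such subalgebras of $\vN(F)$ was raised by Popa in the
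amenable case (see~\cite{BDH}). For subalgebras of the form $\vN(H)$, it
is closely tied to an older problem, that of finding the groups whose von
Neumann algebra is a free group factor.

Both problems have recently seen much progress. The works closest to ours
are, in order of appearance:
\begin{itemize}
\item Shlyakhtenko's proof~\cite{ShF} that the von Neumann algebras of
surface groups are free group factors, as conjectured by de la Harpe and
Voiculescu;
\item OpenAI's proof~\cite{OAI} that the free group factors are all
isomorphic, by means of trace-preserving flows built from finitely
supported cocycles;
\item Shlyakhtenko's work~\cite{ShC} on free complementation, which treats
maximal cyclic subgroups and doubles along them; and
\item the proof in~\cite{Lim} that the von Neumann algebra of every
non-abelian limit group is a free group factor.
\end{itemize}
The non-free groups just mentioned all split over cyclic subgroups. To go
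beyond them, one needs free complements for subgroups of higher rank.
Rank then becomes an obstruction, even though the free group factors
themselves do not remember it.

A finitely generated subgroup $H\le F$ is \emph{strictly compressed} if
$\rk(H)<\rk(K)$ whenever $H<K\le F$. Our main result is the following.

\begin{thm}\label{main}
Let $F$ be a free group of finite rank and let $H$ be a finitely
generated, non-cyclic subgroup of $F$. The following are equivalent:
\begin{itemize}
\item[(a)] $H$ is strictly compressed in $F$;
\item[(b)] for every finitely generated $K$ with $H<K\le F$, we have
$\vN(K)=\vN(H)*N$ for a subalgebra $N$ isomorphic to $\vN(K)$;
\item[(c)] $\vN(H)$ is freely complemented in $\vN(K)$ for every algebraic
extension $K$ of $H$ in $F$.
\end{itemize}
Moreover, it is decidable whether these conditions hold.
\end{thm}

Algebraic extensions are recalled in Section~\ref{sec compressed}. They
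are finite in number, and this enables us to enlarge any finitely
generated subgroup to a strictly compressed one without increasing its
rank. Applying this to the edge groups of a splitting, we obtain our
second result. Here a free-by-cyclic group is a group mapping onto $\Z$
with free kernel, possibly of infinite rank.

\begin{thm}\label{groups}
Let $G$ be a non-elementary hyperbolic group which is locally quasiconvex
and virtually free-by-cyclic. Then $G$ has a finite index subgroup $G_0$
such that $\vN(G_0)$ is a free group factor.
\end{thm}

Among these groups are many that do not split over a cyclic subgroup,
even virtually. To our knowledge, no such conclusion was known for them.

Section~\ref{sec prelim} contains the background, including a theorem of
Jaikin-Zapirain~\cite{JZ} which translates strict compressedness into
$\ell^2$ terms. In Section~\ref{sec cocycles}, we deduce from it that the
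values of a cocycle on a basis of $H$ can be prescribed exactly, with
exponential decay. This is the main new step.

Section~\ref{sec flows} turns these cocycles into automorphisms, and
Section~\ref{sec complements} completes the proof of Theorem~\ref{main}.
The flows and the iteration used in these two sections come
from~\cite{OAI}. Limits of flows, and their use in producing free
complements, appear in~\cite{ShC}. We give full proofs of the versions we
need, in which a non-cyclic subgroup has to be controlled exactly.

Theorem~\ref{groups} is proved in Section~\ref{sec groups}, and
Section~\ref{sec open} describes the cases that our results leave open.

\section{Preliminaries}\label{sec prelim}

From now on, $F$ is a free group with a finite basis $A$ of cardinality
$r$, and $|g|$ is the length of $g\in F$ with respect to $A$.

\subsection{Compressed subgroups}\label{sec compressed}

A finitely generated subgroup $H\le F$ is \emph{compressed} if
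$\rk(H)\le\rk(K)$ whenever $H\le K\le F$. This notion is due to Dicks and
Ventura~\cite{DV}, and we take its strict version from Miasnikov, Ventura
and Weil~\cite{MVW}.

An overgroup $K$ of $H$ is an \emph{algebraic extension} of $H$ if no
proper free factor of $K$ contains $H$. We use Takahasi's
theorem~\cite{Ta} in the form given in~\cite[Section 3.1]{MVW}: a finitely
generated subgroup $H$ has finitely many algebraic extensions in $F$,
these are finitely generated and computable, and each overgroup of $H$ has
one of them as a free factor.

\begin{lem}\label{hull}
Let $H$ be a finitely generated subgroup of $F$.
\begin{itemize}
\item[(i)] $H$ is strictly compressed if and only if its proper algebraic
extensions all have rank greater than $\rk(H)$. This is decidable.
\item[(ii)] $H$ lies in a strictly compressed subgroup of rank at most
$\rk(H)$.
\end{itemize}
\end{lem}

\begin{proof}
A proper overgroup of $H$ either has $H$ as a proper free factor, or has a
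proper algebraic extension of $H$ as a free factor. This gives (i). The
overgroups of $H$ of least rank are algebraic extensions, so one of them
is maximal for inclusion. That one is strictly compressed.
\end{proof}

If $H$ is strictly compressed of rank $k$ and $g\notin H$, then every
overgroup of $\langle H,g\rangle$ has rank at least $k+1$. Hence
\begin{equation}\label{onemore}
\langle H,g\rangle=H*\langle g\rangle,\quad\text{and this subgroup is
compressed.}
\end{equation}

\subsection{Cocycles and cochains}

The group $F$ acts on real functions on $F$ by
$(ga)(\gamma)=a(g\inv\gamma)$. We write $\delta$ for the indicator
function of the identity. A \emph{cocycle} is a map $c\colon F\to\R^F$
such that $c(gh)=c(g)+g\,c(h)$. Its values on $A$ determine it, and they
can be chosen freely. We call $c$ finitely supported (resp.\ square
summable) if its values are. For $b\in\R[F]$, right convolution gives a
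new cocycle $cb\colon g\mapsto c(g)b$.

Let $T$ be the Cayley tree of $F$, let $C$ be the space of finite real
$1$-chains on $T$, and let $[\gamma,\gamma']\in C$ be the geodesic from
$\gamma$ to $\gamma'$. The formula
\begin{equation}\label{dictionary}
c(g)(\gamma\inv)=\omega([\gamma,\gamma g])
\end{equation}
is a bijection between cocycles $c$ and $1$-cochains $\omega$ on $T$.

Let $H\le F$ have basis $h_1,\dots,h_k$. We put
$p_{\gamma,j}=[\gamma,\gamma h_j]$, and we let $Z_H\subseteq C$ be the
span of these chains. They are linearly independent, because the graph on
$F$ with edges $(\gamma,\gamma h_j)$ is a forest. A cochain is \emph{flat}
if it vanishes on $Z_H$, that is, if its cocycle vanishes on $H$.

\begin{thm}[Jaikin-Zapirain \cite{JZ}]\label{jaikin}
Let $H\le F$ have basis $h_1,\dots,h_k$.
\begin{itemize}
\item[(i)] If $H$ is compressed, then the tuples $(c(h_1),\dots,c(h_k))$,
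with $c$ a square summable cocycle, are dense in $\ell^2(F,\R)^k$.
\item[(ii)] If $H$ is strictly compressed, then every chain in $C$ on
which all square summable flat cochains vanish belongs to $Z_H$.
\end{itemize}
\end{thm}

Let us relate this to the language of~\cite{JZ}. Write $\calU$ for the
algebra of operators affiliated with $\vN(F)$, and $I_G$ for the
augmentation ideal of $\R[G]$. The boundary map identifies $C$ with $I_F$
and $Z_H$ with $\R[F]I_H$. Statement (i) says that compressed subgroups
are $L^2$-independent: the chains $p_{1,j}$ are linearly independent in
$\calU\otimes_{\R[F]}C$.

The $L^2$-subgroup rigidity of $F$ says that the kernel of
$I_F\to\calU\otimes_{\R[F]}(C/Z_H)$ is $\R[F]I_K$ for some subgroup
$K\ge H$. (The statement over $\mathbb Q$ implies the one over $\R$, since
the Linnell division ring of $\mathbb Q[F]$ is linearly disjoint from
$\R$.) If $H$ is strictly compressed, then $K=H$ by (i)
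and~\eqref{onemore}. Thus a chain $v\notin Z_H$ is independent of the
$p_{1,j}$ over $\calU$, and so it is not in the $\ell^2$-closure of $Z_H$.
Its projection on $Z_H^\perp$ is a flat cochain that does not vanish on
$v$, which is (ii).

\subsection{Von Neumann algebras}

All our von Neumann algebras come with a faithful normal tracial state
$\tau$, which is preserved by all embeddings and isomorphisms. We write
$\|\cdot\|_\infty$ for the operator norm and $\|u\|_2=\tau(u^*u)^{1/2}$.
We identify a group $G$ with its canonical unitaries in $\vN(G)$, and we
refer to~\cite{VDN} for free probability.

If $a$ is a function on $F$, let $a_n$ be its restriction to the words of
length $n$, and put
$$\|a\|_*=\sum_{n\ge0}(n+1)^2\|a_n\|_2 .$$
The space $\calS$ of real functions with $\|a\|_*<\infty$ is invariant
under left and right translations. A cocycle with values in $\calS$ is
called \emph{rapid}. Haagerup's inequality~\cite{Ha} states that the
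operator of convolution by $a_n$ satisfies
\begin{equation}\label{haagerup}
\|a_n\|_\infty\le(n+1)\|a_n\|_2 .
\end{equation}
In particular, $\calS\subseteq\vN(F)$.

\section{Rapid cocycles}\label{sec cocycles}

\subsection{Prescribing the values on a subgroup}

Theorem~\ref{jaikin}~(i) only provides approximate values on $H$, and it
says nothing about decay. For strictly compressed subgroups, surgery on
the tree $T$ removes both defects.

\begin{prop}\label{interpolation}
Let $H$ be strictly compressed, with basis $h_1,\dots,h_k$. For each $i$,
there is a rapid cocycle $c_i$ such that $c_i(h_i)=\delta$ and
$c_i(h_j)=0$ for $j\ne i$.
\end{prop}

\begin{proof}
Call a cochain a \emph{solution} if it takes the value $1$ on $p_{1,i}$
and the value $0$ on every other $p_{\gamma,j}$. Solutions exist, since
these chains are linearly independent. By~\eqref{dictionary}, it is enough
to find a solution whose $\ell^2$-norm outside the ball of radius $n$
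decays exponentially with $n$.

Let $\ell=\max_j|h_j|$. For a vertex $v$, let $B_v$ be the set of edges of
the ball of radius $\ell$ about $v$, and let $Z_v$ be the space of chains
in $Z_H$ supported on $B_v$. For $v\ne1$, let $T_v$ be the set of edges
lying beyond $v$, as seen from $1$.

By Theorem~\ref{jaikin}~(ii) and finite-dimensional duality, every cochain
$\nu$ on $B_v$ that vanishes on $Z_v$ extends to a square summable flat
cochain on $T$. Choosing the extension linearly, we can make its norm at
most $D\|\nu\|_2$. Since $Z_H$ is invariant under $F$, the constant $D$
does not depend on $v$.

The space $Z_1$ is finite-dimensional, so it lies in the span of finitely
many $p_{\gamma,j}$. As $Z_v=vZ_1$, there is $n_0>\ell$ such that
$p_{1,i}$ occurs in no element of $Z_v$ when $|v|\ge n_0$. For these $v$,
every solution $\omega$ vanishes on $Z_v$. Extend $\omega|_{B_v}$ to a
flat cochain as above, and let $\omega^v$ be equal to this extension on
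$T_v$ and to $\omega$ elsewhere. A path $p_{\gamma,j}$ meeting both $T_v$
and its complement passes through $v$, and hence lies in $B_v$. Moreover
$p_{1,i}$ avoids $T_v$. Therefore $\omega^v$ is again a solution. It
agrees with $\omega$ outside $T_v\setminus B_v$, and
\begin{equation}\label{surgery}
\|\omega^v|_{T_v}\|_2\le D\,\|\omega|_{B_v}\|_2 .
\end{equation}

Starting from any solution, perform this operation successively at the
vertices of length $n_0$. The corresponding sets $T_v$ are disjoint and
cover all but finitely many edges, so the result is square summable. The
square summable solutions thus form a non-empty closed affine subspace of
a Hilbert space. Let $\omega$ be its element of least norm.

Comparing $\omega$ with $\omega^v$, we get from~\eqref{surgery} that
$\|\omega|_{T_v}\|_2\le D\|\omega|_{B_v}\|_2$ whenever $|v|\ge n_0$. Put
$t_n=\sum_{|v|=n}\|\omega|_{T_v}\|_2^2$. For $|v|=n$, the edges of $B_v$
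are counted in $t_{n-\ell}$ and not in $t_{n+\ell}$, and each edge belongs
to a bounded number of sets $B_v$. So there is a constant $D'$ such that
$$t_{n+\ell}\le t_n\le D'(t_{n-\ell}-t_{n+\ell})\qquad(n\ge n_0).$$
Hence $t_{n+\ell}\le\frac{D'}{1+D'}\,t_{n-\ell}$, and $t_n$ decays
exponentially.
\end{proof}

\subsection{Small cocycles vanishing on a subgroup}

The isomorphism of~\cite{OAI} relies on cocycles that are small on the
generators and close to $\delta$ on some long word. We need such cocycles
to vanish on $H$.

\begin{prop}\label{small}
Let $H<F$ be a proper, non-cyclic, strictly compressed subgroup and let
$\varepsilon>0$. There exist $w\in F$ and a rapid cocycle $c$ vanishing on
$H$, such that $\|c(w)-\delta\|_2<\varepsilon$ and
$\|c(x)\|_2<\varepsilon$ for all $x\in A$.
\end{prop}

\begin{proof}
Fix $g\notin H$. By~\eqref{onemore} and Theorem~\ref{jaikin}~(i), there is
a cocycle $c'$ for which $\|c'(g)-\delta\|_2$ and the $\|c'(h_i)\|_2$ are
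as small as we wish. Truncating its values on $A$, we may take $c'$
finitely supported. With $c_i$ as in Proposition~\ref{interpolation}, the
rapid cocycle
$$c_0=c'-\sum_i c_i\,c'(h_i)$$
vanishes on $H$. The $c_i(g)$ are bounded operators, so we can arrange
that $f=c_0(g)$ satisfies $\|f-\delta\|_2<\varepsilon/4$. Fix a number
$R>\frac2\varepsilon\max_{x\in A}\|c_0(x)\|_\infty$.

Since $H$ is not cyclic, it contains for each $n$ a basis $s_1,\dots,s_n$
of a free subgroup. Put
$$w=s_1g\,s_2g\cdots s_ng,\qquad u_l=s_1g\cdots s_{l-1}g\,s_l,\qquad
U=u_1+\dots+u_n .$$
Then $c_0(w)=Uf$. By~\eqref{onemore}, the elements $s_1,\dots,s_n,g$ form
a basis of a free group, and $u_1,\dots,u_n,g$ is another basis of it. By
the free central limit theorem, the spectral measure of $|U|/\sqrt n$
converges to the quarter-circle law. We can therefore choose $n$ so that
the spectral projection $q$ of $|U|$ for $[0,R)$ has trace less than
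$\varepsilon^2/4$.

Let $p$ be the spectral projection of $|f|$ for $[0,\frac12)$. We have
$\|p\|_2\le\|(1-f)p\|_2+\frac12\|p\|_2$, so $\tau(p)<\varepsilon^2/4$. The
closed right-invariant subspace
$$E=\{\xi\in\ell^2(F)\mid p\xi=0,\ qf\xi=0\}$$
has von Neumann dimension greater than $1-\varepsilon^2/2$, and
$\|Uf\xi\|_2\ge\frac R2\|\xi\|_2$ on $E$. Hence $UfE$ is a closed
right-invariant subspace of the same dimension. Let $b\in E$ be such that
$Ufb$ is the projection of $\delta$ on $UfE$. Then
$$\|Ufb-\delta\|_2^2=1-\dim E<\varepsilon^2
\quad\text{and}\quad
\|c_0(x)b\|_2\le\tfrac2R\|c_0(x)\|_\infty<\varepsilon\quad(x\in A).$$
The two strict bounds persist if we replace $b$ by its real part, and then
by a close finitely supported function. The cocycle $c=c_0b$ has the
required properties.
\end{proof}

\section{Automorphisms defined by cocycles}\label{sec flows}

In this section, $y$ is a new letter and $M=\vN(F*\langle y\rangle)$. Our
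goal is the following statement.

\begin{prop}\label{flow}
For every rapid cocycle $c$, there is an automorphism $\alpha$ of $M$
fixing $y$ and such that, for all $g\in F$,
\begin{equation}\label{displacement}
\|\alpha(g)-g\|_2\le2\|c(g)\|_2,\qquad
\|\alpha(g)-yg\|_2\le2\|c(g)-\delta\|_2 .
\end{equation}
\end{prop}

Write $y=e^{iS}$, where $S\in\vN(\langle y\rangle)$ is self-adjoint and
uniformly distributed on $[-\pi,\pi]$. Then $\tau(S)=0$ and $\|S\|_2<2$.
For $b\in\vN(\langle y\rangle)$ and $\gamma\in F$, put
$b_\gamma=\gamma b\gamma\inv$. The algebras
$\gamma\vN(\langle y\rangle)\gamma\inv$ are free, and we let $B$ be the
von Neumann algebra that they generate. In particular, the $S_\gamma$ are
pairwise orthogonal. We denote by $\sigma$ the action of $F$ on $B$ by
conjugation.

\subsection{Finitely supported cocycles}

Let $c$ be finitely supported. Given a tuple $(X_x)_{x\in A}$ in $M$, let
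$X_g$ be the value of the word $g$ on this tuple, with inverses read as
adjoints. Following~\cite{OAI}, we consider the differential equation
\begin{equation}\label{ode}
\frac{d}{dt}X_g=i\Big(\sum_{\gamma\in F}c(g)(\gamma)\,
X_\gamma SX_\gamma^*\Big)X_g,\qquad X_g(0)=g,
\end{equation}
for $g\in A$. It is polynomial, and the sum in parentheses is
self-adjoint. So its solution stays unitary, exists for all $t$, and is
real analytic in $t$. By the cocycle identity, \eqref{ode} then holds for
every $g\in F$.

\begin{lem}\label{finite flow}
There is a one-parameter group $(\alpha^c_t)$ of automorphisms of $M$
fixing $y$, preserving $B$, and such that $\alpha^c_t(g)=X_g(t)$ for
$g\in F$. The automorphism $\alpha^c_1$ satisfies~\eqref{displacement}.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the algebraic free product of $\C[F]$ and
$\vN(\langle y\rangle)$. Let $\pi_t\colon\mathcal A\to M$ be the
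$*$-homomorphism which is the identity on $\vN(\langle y\rangle)$ and
sends $g$ to $X_g(t)$. Let $\partial$ be the derivation of $\mathcal A$
which vanishes on $\vN(\langle y\rangle)$ and sends $g$ to
$i\sum_\gamma c(g)(\gamma)S_\gamma\,g$. Then
$\frac d{dt}\pi_t(u)=\pi_t(\partial u)$ for $u\in\mathcal A$.

We claim that $\tau\circ\pi_0\circ\partial=0$. The algebra $\mathcal A$ is
spanned by elements $ug$, where $g\in F$ and $u$ is a product of elements
$b_\gamma$. If $g\ne1$, then $\pi_0(\partial(ug))$ lies in $Bg$ and has
trace zero. If $g=1$, we use the formula
$$\partial(b_\gamma)=\sum_{\gamma'}c(\gamma)(\gamma')\,
i[S_{\gamma'},b_\gamma].$$
It shows that $\partial u$ is a finite linear combination of derivatives
at $s=0$ of elements $u(s)$, each obtained from $u$ by conjugating all the
factors with a given index $\gamma$ by a given unitary
$e^{isS_{\gamma'}}$. If $\gamma'=\gamma$, then $u(s)=u$. Otherwise this
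unitary belongs to the algebra generated by the free factors of $B$ with
index different from $\gamma$, and the conjugated factor is still free
from that algebra. In both cases the trace of $u(s)$ is constant, and the
claim follows.

All the derivatives of the analytic function $t\mapsto\tau(\pi_t(u))$
therefore vanish at $0$, so it is constant. Thus $\pi_t$ induces an
embedding $\alpha^c_t\colon M\to M$. Uniqueness of solutions gives
$\alpha^c_s\alpha^c_t=\alpha^c_{s+t}$, so these embeddings are
automorphisms. Equation~\eqref{ode} can be solved within the closed
subspace $\prod_{x\in A}Bx$, so $X_g(t)\in Bg$ and $\alpha^c_t(B)=B$.

Finally, for $s\in\{0,1\}$, equation~\eqref{ode} gives
$$\Big\|\frac d{dt}\big(e^{-istS}X_g\big)\Big\|_2
=\Big\|\sum_\gamma(c(g)-s\delta)(\gamma)\,\alpha^c_t(S_\gamma)\Big\|_2
\le2\|c(g)-s\delta\|_2 .$$
Integrating over $[0,1]$ yields~\eqref{displacement}.
\end{proof}

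\subsection{Dependence on the cocycle}

In order to pass to rapid cocycles, we need an estimate that does not
involve the size of the support.

\begin{lem}\label{commutator}
Let $\eta\colon F\to B$ satisfy $\eta(gh)=\eta(g)+\sigma_g(\eta(h))$, and
let $m=\max_{x\in A}\|\eta(x)\|_2$. For every $a\in\R[F]$,
$$\Big\|\sum_\gamma a(\gamma)\,[\eta(\gamma),S_\gamma]\Big\|_2
\le D_r\,\|a\|_*\,m,\qquad\text{where }D_r=2\pi(1+\sqrt{2r}).$$
\end{lem}

\begin{proof}
Let $P_\gamma$ be the projection of $L^2(B)$ on the closed span of the
reduced words whose first letter comes from the free factor of index
$\gamma$. These projections are pairwise orthogonal, their sum $\Pi$ is
the projection on $L^2(B)\ominus\C$, and
$\sigma_gP_\gamma=P_{g\gamma}\sigma_g$. In particular, $\sigma$ is a
multiple of the regular representation on the range of $\Pi$.

Commutators have trace zero, so they are fixed by $\Pi$. The map
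$g\mapsto\eta(g)^*$ satisfies the same hypothesis as $\eta$. It is
therefore enough to bound the norm of
$\sum_\gamma a(\gamma)\Pi S_\gamma\eta(\gamma)$ by
$\frac12D_r\|a\|_*m$. Since $\tau(S)=0$, left multiplication by $S_\gamma$
maps the range of $1-P_\gamma$ into that of $P_\gamma$. Hence
$$\Pi S_\gamma=P_\gamma S_\gamma+Q_\gamma,\qquad\text{where }
Q_\gamma=\Pi(1-P_\gamma)S_\gamma P_\gamma .$$

The vectors $P_\gamma S_\gamma\eta(\gamma)$ are pairwise orthogonal, of
norm at most $\pi|\gamma|m$. Their contribution is at most
$\pi\|a\|_*m$.

For the other terms, we expand $\eta(\gamma)$ along the reduced word
$\gamma$, and we use $Q_{uv}\sigma_u=\sigma_uQ_v$. Writing $v_1$ for the
first letter of $v$, we get
$$\sum_{|\gamma|=n}a(\gamma)Q_\gamma\eta(\gamma)
=\sum_{j=0}^{n-1}\ \sum_{|v|=n-j}
\Big(\sum_{|u|=j}a_n(uv)\,\sigma_u\Big)Q_v\eta(v_1).$$
By~\eqref{haagerup}, the operator in parentheses has norm at most
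$(j+1)\big(\sum_{|u|=j}a_n(uv)^2\big)^{1/2}$ on the range of $\Pi$. On the
other hand,
$$\sum_{v\ne1}\|Q_v\eta(v_1)\|_2^2
\le\pi^2\sum_{z\in A\cup A\inv}\sum_v\|P_v\eta(z)\|_2^2
\le2r\pi^2m^2 .$$
By the Cauchy--Schwarz inequality, the term of index $j$ has norm at most
$(j+1)\pi\sqrt{2r}\,\|a_n\|_2\,m$. Summing over $j$ and $n$ gives at most
$\pi\sqrt{2r}\,\|a\|_*m$.
\end{proof}

\begin{lem}\label{lipschitz}
Let $c,c'$ be finitely supported cocycles such that $\|c(x)\|_*\le R$,
$\|c'(x)\|_*\le R$ and $\|c(x)-c'(x)\|_2\le\Delta$ for all $x\in A$. Then
$$\|\alpha^c_t(x)-\alpha^{c'}_t(x)\|_2\le2\Delta\,e^{D_rR}
\qquad(x\in A,\ |t|\le1).$$
\end{lem}

\begin{proof}
For $\lambda\in[0,1]$, let $c_\lambda=(1-\lambda)c+\lambda c'$,
$\alpha=\alpha^{c_\lambda}_t$ and $X_g=\alpha(g)$. The $X_g$ depend
smoothly on $(t,\lambda)$. Put
$$V_g=(\partial_tX_g)X_g^*,\qquad W_g=(\partial_\lambda X_g)X_g^* .$$
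Comparing mixed derivatives gives
$\partial_t(X_x^*W_xX_x)=X_x^*(\partial_\lambda V_x)X_x$.
By~\eqref{ode},
$$\partial_\lambda V_x=i\sum_\gamma(c'-c)(x)(\gamma)\,\alpha(S_\gamma)
+i\sum_\gamma c_\lambda(x)(\gamma)\,[W_\gamma,\alpha(S_\gamma)].$$
We have $W_g\in B$ and $W_{gh}=W_g+X_gW_hX_g^*$, so
Lemma~\ref{commutator} applies to $\eta(g)=\alpha\inv(W_g)$. With
$m(t)=\max_{x\in A}\|W_x\|_2$, it gives
$$\|\partial_\lambda V_x\|_2\le2\Delta+D_rR\,m(t).$$
Since $m(0)=0$, Gr\"onwall's inequality shows that
$m(t)\le2\Delta e^{D_rR}$ for $|t|\le1$. We conclude by integrating over
$\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flow}]
Let $c^{(n)}$ be the cocycle whose value at $x\in A$ is the restriction of
$c(x)$ to the ball of radius $n$, and let
$\alpha^{(n)}_\pm=\alpha^{c^{(n)}}_{\pm1}$. By Lemma~\ref{lipschitz}, the
unitaries $\alpha^{(n)}_\pm(x)$ converge in $\|\cdot\|_2$ for each
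$x\in A$. The maps $\alpha^{(n)}_\pm$ fix $y$ and are isometric, so they
converge pointwise in $\|\cdot\|_2$ to embeddings
$\alpha_\pm\colon M\to M$. They satisfy
$\alpha^{(n)}_+\alpha^{(n)}_-=\mathrm{id}$, and by isometry again
$\alpha_+\alpha_-=\mathrm{id}$. So $\alpha=\alpha_+$ is an automorphism.
For each $g$, we have $c^{(n)}(g)\to c(g)$ in $\ell^2(F)$, and
hence~\eqref{displacement} passes to the limit.
\end{proof}

\section{Free complements}\label{sec complements}

\subsection{Existence}

We first find a free complement after adding new generators. Let $F_k$ be
the free group on new letters $y_1,\dots,y_k$.

\begin{prop}\label{stable}
Let $H\le F$ be strictly compressed, of rank $k$. Then
$\vN(F*F_k)=\vN(H)*N$ for a subalgebra $N$ isomorphic to $\vN(F)$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{flow} to the cocycle $c_i$ of
Proposition~\ref{interpolation}, with $y=y_i$. Extend the resulting
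automorphism to $\vN(F*F_k)$ by fixing the other $y_j$. It maps $h_i$ to
$y_ih_i$, and it fixes all the $y_j$ and all the other $h_j$. The
composite $\alpha$ of these $k$ automorphisms maps $h_i$ to $y_ih_i$ for
every $i$. Since $A\cup\{y_1h_1,\dots,y_kh_k\}$ is a basis of $F*F_k$, we
can take $N=\alpha\inv(\vN(F))$.
\end{proof}

The new generators are then absorbed by the iteration of~\cite{OAI}, which
Proposition~\ref{small} allows us to carry out without moving $H$.

\begin{prop}\label{absorb}
Let $H<F$ be a proper, non-cyclic, strictly compressed subgroup and let
$z$ be a new letter. There is an isomorphism
$\vN(F)\to\vN(F*\langle z\rangle)$ which is the identity on $\vN(H)$.
\end{prop}

\begin{proof}
Let $M=\vN(F*\langle z\rangle)$. For $w\in F$, let
$\rho_w\colon\C[F*\langle z\rangle]\to\C[F]$ be the retraction mapping $z$
to $w$. Given $\varepsilon>0$, take $w$ and $c$ as in
Proposition~\ref{small}, and apply Proposition~\ref{flow} with
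$y=zw\inv$. We obtain an automorphism $\beta$ of $M$, fixing $H$
pointwise, such that
$$\|\beta(w)-z\|_2<2\varepsilon,\qquad
\|\beta(x)-x\|_2<2\varepsilon\quad(x\in A).$$
For a fixed $p\in\C[F*\langle z\rangle]$, it follows that
$\|\beta(\rho_w(p))-p\|_2\le D(p)\varepsilon$, where $D(p)$ depends only
on $p$.

We choose such pairs $(\beta_n,w_n)$ inductively, and we write
$\theta_n=\beta_1\circ\dots\circ\beta_n$ and $\theta_0=\mathrm{id}$. At
step $n$, we first choose, for each $u\in A\cup\{z\}$, an element
$p_{n,u}\in\C[F*\langle z\rangle]$ such that
$\|\theta_{n-1}(p_{n,u})-u\|_2<1/n$. We then take $\varepsilon$ so small
that, with $q_{n,u}=\rho_{w_n}(p_{n,u})$,
\begin{itemize}
\item $\|\beta_n(q_{n,u})-p_{n,u}\|_2<1/n$ for each $u$;
\item $\|\beta_n(q)-q\|_2<2^{-n}$ if $q\in A$, or if $q=q_{m,u}$ with
$m<n$.
\end{itemize}

By the second condition, $\theta_n(x)$ converges in $\|\cdot\|_2$ for each
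$x\in A$. The restrictions of the $\theta_n$ to $\vN(F)$ therefore
converge to an embedding $\theta\colon\vN(F)\to M$, which is the identity
on $\vN(H)$. The two conditions together give
$\|\theta(q_{n,u})-u\|_2<2/n+2^{-n}$. So the von Neumann algebra
$\theta(\vN(F))$ contains $A\cup\{z\}$, and $\theta$ is onto.
\end{proof}

\begin{cor}\label{existence}
Let $H<F$ be a proper, non-cyclic, strictly compressed subgroup. Then
$\vN(F)=\vN(H)*N$, with $N$ isomorphic to $\vN(F)$. For every countable
group $P$ containing $H$, we have
$$\vN(F*_HP)\cong\vN(F*P).$$
\end{cor}

\begin{proof}
Applying Proposition~\ref{absorb} $k$ times to the free factor $\vN(F)$
gives an isomorphism $\vN(F)\to\vN(F*F_k)$ which is the identity on
$\vN(H)$. The first statement follows from Proposition~\ref{stable}. For
the second one,
$$\vN(F*_HP)=(N*\vN(H))*_{\vN(H)}\vN(P)=N*\vN(P).\qedhere$$
\end{proof}

\subsection{Obstructions}

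We now turn to the converse, which rests on matrix approximations. We use
two facts about Jung's notion of strong $1$-boundedness. First, a free
product of two Connes-embeddable algebras, one of them diffuse and the
other different from $\C$, is not strongly $1$-bounded (Voiculescu and
Jung, see~\cite{Ju} and the introduction of~\cite{HJK1}). Second, if $G$
is an infinite, finitely presented, sofic group whose first $\ell^2$-Betti
number vanishes, then $\vN(G)$ is strongly $1$-bounded
(Shlyakhtenko~\cite{ShB}, see also~\cite[Theorem 1.1]{HJK2}).

\begin{prop}\label{obstruction}
Let $H\le F$ be finitely generated and non-cyclic, and suppose that
$\vN(F)=\vN(H)*N$. Then
\begin{itemize}
\item[(i)] $H$ is compressed in $F$;
\item[(ii)] either $H=F$ or $\rk(H)<\rk(F)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $h_1,\dots,h_k$ be a basis of $H$. Note that $N$ is
Connes-embeddable, being a subalgebra of $\vN(F)$.

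Suppose that $H\le K\le F$, where $K$ has rank $m<k$. Writing the $h_i$ in
a basis of $K$ defines a word map $\Phi\colon U(n)^m\to U(n)^k$, which is
Lipschitz for the normalized Hilbert--Schmidt norm, uniformly in $n$. Let
$Y_n\in U(n)^k$ be Haar distributed. By Voiculescu's asymptotic freeness
theorem, there is almost surely an embedding of $\vN(H)*N$ in an
ultraproduct of the algebras $M_n(\C)$ which maps $(h_i)_i$ to the class
of $(Y_n)_n$. Lifting a basis of $K$ to unitary matrices, we find that,
almost surely,
$$\liminf_n\ \mathrm{dist}\big(Y_n,\Phi(U(n)^m)\big)=0 .$$
However, there is a constant $D$ such that, for small $\varepsilon$, the
space $U(n)^m$ has an $\varepsilon$-net with at most
$(D/\varepsilon)^{mn^2}$ points, and balls of radius $\varepsilon$ in
$U(n)^k$ have measure at most $(D\varepsilon)^{kn^2}$ (see~\cite{Sz}). So
the distance above is less than $\varepsilon$ with probability at most
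$(D'\varepsilon)^{(k-m)n^2}$, for another constant $D'$. For small
$\varepsilon$, this contradicts the Borel--Cantelli lemma, and (i) is
proved.

Now suppose that $H\ne F$ and $k=r$. By (i) and Theorem~\ref{jaikin}~(i),
the map $c\mapsto(c(h_i))_i$ is an equivariant operator on $\ell^2(F)^r$
with dense image. It is therefore injective. Consider the finitely
presented group
$$G=F*_H(H\times\Z).$$
Since $H$ is closed in the profinite topology of $F$ (M.~Hall), the
virtually free groups $\bar F*_{\bar H}(\bar H\times\Z)$, with $\bar F$ a
finite quotient of $F$, separate the elements of $G$. So $G$ is residually
finite, and hence sofic.

The group $H\times\Z$ is non-amenable and its first $\ell^2$-Betti number
is zero. After subtracting a coboundary, any cocycle $G\to\ell^2(G)$ thus
vanishes on $H\times\Z$. It then vanishes on $F$ by the injectivity above,
because $\ell^2(G)$ is a multiple of $\ell^2(F)$. Hence the first
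$\ell^2$-Betti number of $G$ is zero, and $\vN(G)$ is strongly
$1$-bounded. But $\vN(G)=N*\vN(H\times\Z)$ with $N\ne\C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If (a) holds, then $H$ is strictly compressed in each of its overgroups,
and (b) follows from Corollary~\ref{existence}. Algebraic extensions are
finitely generated, so (b) implies (c). If (c) holds, then
Proposition~\ref{obstruction}~(ii) shows that every proper algebraic
extension of $H$ has rank greater than $\rk(H)$. Lemma~\ref{hull}~(i) then
gives (a), as well as decidability.
\end{proof}

\section{Free-by-cyclic groups}\label{sec groups}

An action on a tree is \emph{$\kappa$-acylindrical} if the fixed set of
each non-trivial element has diameter at most $\kappa$. Let us call a
vertex \emph{redundant} if it has valence two and its stabilizer fixes
both adjacent edges. We use the following three results.
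\begin{itemize}
\item If a finitely presented group maps onto $\Z$ and $t$ is a preimage
of $1$, then the group is an HNN extension with stable letter $t$, whose
base and associated subgroups are finitely generated and lie in the kernel
(Bieri and Strebel~\cite{BS}).
\item If $U$ is a quasiconvex subgroup of a hyperbolic group, there is a
bound on the number of distinct cosets of $U$ that an infinite subgroup
can fix (Gitik, Mitra, Rips and Sageev~\cite{GMRS}).
\item If an $m$-generated group acts minimally and $\kappa$-acylindrically
on a tree with no redundant vertex, then the number of orbits of vertices
is at most a number $\beta(\kappa,m)$ depending only on $\kappa$ and $m$
(Weidmann~\cite{We}).
\end{itemize}

\begin{prop}\label{splitting}
Let $G$ be a non-elementary, locally quasiconvex, free-by-cyclic
hyperbolic group. Then $G$ has a finite index subgroup which is either
free, or of the form $W*_HP$, where $W$ and $P$ are free of finite rank
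and $H$ is a proper, non-cyclic, strictly compressed subgroup of $W$.
\end{prop}

\begin{proof}
Write $G=K\rtimes\langle t\rangle$ with $K$ free. Then $G$ is an HNN
extension of a finitely generated subgroup $V\le K$, with finitely
generated associated subgroups $U$ and $tUt\inv$. If $U$ is trivial, then
$G$ is free, so we assume that $U$ has rank $k\ge1$. Since $U$ is
quasiconvex and $G$ is torsion-free, the action on the Bass--Serre tree is
$\kappa$-acylindrical for some $\kappa\ge1$.

Put $V_j=t^jVt^{-j}$ and $U_j=t^jUt^{-j}$. Let $n$ be a large integer and
let $s=t^n$. The subgroup $G_0=K\rtimes\langle s\rangle$ is the HNN
extension, with stable letter $s$ and associated subgroups $U_0$ and
$U_n$, of the finitely generated free group
$$W=V_0*_{U_1}V_1*_{U_2}\dots*_{U_{n-1}}V_{n-1}\le K .$$
Let $\calT$ be the Bass--Serre tree of this decomposition of $W$. It is a
subtree of that of $G$. We say that a vertex or an edge of $\calT$ has
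\emph{level} $j$ if it is a coset of $V_j$ or of $U_j$.

By Lemma~\ref{hull}~(ii), there is a strictly compressed subgroup $H$ of
$W$, of rank at most $2k$, containing $U_0$ and $U_n$. These two groups
fix vertices of levels $0$ and $n-1$. If $n>2\kappa+1$, it follows that
$H$ fixes no vertex. As $H$ contains non-trivial elliptic elements, it is
not cyclic. Let $\calT_H$ be its minimal subtree.

A non-trivial elliptic element of $H$ fixes a vertex of $\calT_H$. Its
fixed set is bounded, so it also fixes a vertex which is not redundant for
the action of $H$ on $\calT_H$. Erasing the redundant vertices and
applying Weidmann's theorem, we see that the non-redundant vertices occupy
at most $\beta(\kappa,2k)$ levels. Hence the edges of $\calT$ with
non-trivial stabilizer in $H$ occupy at most
$(2\kappa+2)\beta(\kappa,2k)$ levels. This bound does not depend on $n$.
For $n$ large, there is thus a level $j$, with $1\le j\le n-1$, at which
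all edges have trivial stabilizer in $H$.

Write $W=W^-*_{U_j}W^+$, where $W^-$ is generated by $V_0,\dots,V_{j-1}$
and $W^+$ by $V_j,\dots,V_{n-1}$. The group $H$ acts with trivial edge
stabilizers on the tree of this amalgam. The vertices $W^-$ and $W^+$ are
adjacent and lie in different orbits, so
$$H=H^-*H^+*H',\qquad\text{where }H^\pm=H\cap W^\pm .$$
Note that $U_0\le H^-$ and $U_n\le H^+$. Let $P$ be the HNN extension of
$H$ with stable letter $s$ and associated subgroups $U_0$ and $U_n$. Then
$G_0=W*_HP$ and
$$P=\langle s\rangle*H'*\big(sH^-s\inv*_{U_n}H^+\big).$$
The last factor is a finitely generated subgroup of $K$, so $P$ is free of
finite rank. If $H=W$, then $G_0=P$ is free. Otherwise $G_0$ has the
announced form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
The hypotheses pass to finite index subgroups, so we may assume that $G$
is free-by-cyclic. Let $G_0$ be the subgroup given by
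Proposition~\ref{splitting}. Either $G_0$ is a non-abelian free group, or
$\vN(G_0)\cong\vN(W*P)$ by Corollary~\ref{existence}.
\end{proof}

\begin{cor}\label{examples}
Let $G$ be a finitely generated group, not virtually cyclic, of one of the
following kinds:
\begin{itemize}
\item[(i)] a one-relator group with torsion;
\item[(ii)] a one-relator group with negative immersions, that is, one
whose two-generator subgroups are all free;
\item[(iii)] a convex cocompact Kleinian group of infinite covolume.
\end{itemize}
Then $G$ has a finite index subgroup whose von Neumann algebra is a free
group factor.
\end{cor}

\begin{proof}
The groups in (i) and (ii) are virtually free-by-cyclic by Kielak and
Linton~\cite{KL}, and they are hyperbolic and locally quasiconvex by
Linton~\cite{Li}. The groups in (iii) are hyperbolic, and locally
quasiconvex by a theorem of Thurston (see~\cite{Mo}). They are virtually
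compact special~\cite{Wi}, their rational cohomological dimension is at
most $2$, and their second $\ell^2$-Betti number vanishes~\cite{LL}. By
the main theorem of~\cite{KL}, a hyperbolic group with these three
properties is virtually free-by-cyclic. Theorem~\ref{groups} thus applies
in each case.
\end{proof}

\begin{remark}
Case (iii) includes the fundamental groups of compact hyperbolic
$3$-manifolds with non-empty totally geodesic boundary. Their Gromov
boundary is a Sierpi\'nski carpet, so none of their finite index subgroups
splits over a cyclic group. In particular they are not virtually limit
groups, and the subgroup $H$ of Proposition~\ref{splitting} cannot be
replaced by a cyclic one.
\end{remark}

\section{Some open questions}\label{sec open}

We end with two questions that our arguments do not settle.
\begin{itemize}
\item[(1)] Theorem~\ref{main} concerns all the overgroups of $H$ at once.
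For a single ambient group $F$, Corollary~\ref{existence} and
Proposition~\ref{obstruction} leave one case undecided: $H$ is compressed
but not strictly compressed, and $\rk(H)<\rk(F)$. Can $\vN(H)$ be freely
complemented in $\vN(F)$ in that case?

\item[(2)] The proof of Theorem~\ref{groups} requires a cyclic cover of
large degree. If $G$ is as in that theorem and has no non-trivial finite
normal subgroup, is $\vN(G)$ itself a free group factor?
\end{itemize}

\end{document}
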